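\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{dfn}[thrm]{Definition}
\newtheorem{hyp}[thrm]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ba}{\mathscr B_\alpha}
\newcommand{\La}{\mathscr L_\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lambda}
\newcommand{\sa}{\langle}
\newcommand{\da}{\rangle}
\newcommand{\yy}{\langle y\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Unique continuation for the Baouendi operator]{Strong unique continuation for the Baouendi operator with Hardy potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the operator $\Delta_z+|z|^{2\alpha}\Delta_t$ on $\R^m\times\R^k$ has the strong unique continuation property for all potentials of critical size $|V|\le C\rho^{-2}$, where $\rho$ is the intrinsic gauge. This happens if and only if $m=1$ or $\alpha$ is not a badly approximable number. In the remaining cases the property holds for small $C$, and it fails for a real potential with large $C$. In particular, it holds for bounded and for subcritical potentials, for all $m,k\ge1$ and $\alpha>0$. The positive results extend to operators with intrinsically Lipschitz coefficients.
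\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the strong unique continuation property (SUCP) for the Baouendi operator \cite{Ba}
\[
\Ba=\Delta_z+|z|^{2\alpha}\Delta_t,\qquad z\in\R^m,\ t\in\R^k,\ \alpha>0.
\]
The classical theory \cite{AKS} applies off the manifold $M=\{z=0\}$, and all points of $M$ are equivalent under translations in $t$. We therefore work at the origin. Let
\[
\rho=\big(|z|^{2(\alpha+1)}+(\alpha+1)^2|t|^2\big)^{\frac1{2(\alpha+1)}},\qquad \psi=\frac{|z|^{2\alpha}}{\rho^{2\alpha}},\qquad B_R=\{\rho<R\}.
\]
We study the equation
\begin{equation}\label{main}
\Ba u=Vu\quad\text{in }B_R
\end{equation}
under the scale invariant assumption
\begin{equation}\label{V}
|V|\le C_0\,\rho^{-2}.
\end{equation}
No higher power of $\rho^{-1}$ can be allowed, as the functions $u=\exp(-\rho^{-\ve})$ show. For the Laplacian, the SUCP holds under \eqref{V} for every $C_0$, see Pan \cite{Pa}. For $\Ba$ the following was known.

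\begin{itemize}
\item Garofalo \cite{G} and Garofalo--Vassilev \cite{GV} treated subcritical potentials which carry the factor $\psi$, and hence vanish on $M$. See also \cite{BGM}.
\item Garofalo--Shen \cite{GS} ($\alpha=k=1$) and De Bie--Lian \cite{DL} ($\alpha\in\mathbb N$) treated $V\in L^p_{\rm loc}$ for suitable $p$, with $m\ge2$. Potentials with a Sobolev derivative are considered in \cite{AFL}.
\item Banerjee--Mallick \cite{BMal} proved the SUCP for $|V|\le C\psi^\ve\rho^{-2}$, $\ve>0$, when $\alpha=k=1$ and $m$ is even. They asked whether one can take $\ve=0$.
\item Banerjee--Manna \cite{BMan} allowed all $\alpha$ and $|V|\le C\psi\rho^{-2}$, but assumed that $\int_{B_r}u^2\psi=O(e^{-j(\log r)^2})$ for every $j$. They left the SUCP as an open question.
\item Banerjee--Garofalo \cite{BG} proved the SUCP for $|V|\le C\rho^{-2+\delta}$, $\delta>0$, when $m\ge3$ and $0<\alpha\le1$. Their result also covers variable coefficients.
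\end{itemize}

We remove the three restrictions on $m$, $\alpha$ and $\delta$ in \cite{BG}, as far as this is possible. The answer depends on the arithmetic of $\alpha$. Recall that $\alpha$ is \emph{badly approximable} if
\[
\inf_{q\in\mathbb N}\,q\,\dist(q\alpha,\Z)>0.
\]
These numbers form a set of measure zero, which contains every quadratic irrational and no rational number.

\begin{thrm}\label{T1}
Let $m,k\ge1$ and $\alpha>0$. There is $c_*=c_*(m,k,\alpha)\in(0,\infty]$, with $c_*=\infty$ if $m=1$ or $\alpha$ is not badly approximable, such that the following holds. Let $u$ solve \eqref{main}, where $V$ satisfies \eqref{V} and
\begin{equation}\label{small}
\limsup_{\rho\to0}\rho^2|V|<c_*.
\end{equation}
If $u$ vanishes to infinite order at the origin, then $u\equiv0$ in $B_R$.
\end{thrm}

Condition \eqref{small} is always satisfied when $|V|\le C\rho^{-2+\delta}$ with $\delta>0$, and in particular when $V$ is bounded. It is void for every rational $\alpha$ and for almost every $\alpha$, so the question in \cite{BMal} has a positive answer. In all the cases where Theorem \ref{T1} requires smallness, it cannot be dropped.

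\begin{thrm}\label{T2}
Let $m\ge2$, $k\ge1$, and let $\alpha>0$ be badly approximable. There are a real potential $V$, continuous off the origin, with $|V|\le C\psi\rho^{-2}$, and a real solution $u\not\equiv0$ of \eqref{main} in $B_1$ which vanishes to infinite order at the origin.
\end{thrm}

Thus the question in \cite{BMan} has a positive answer for $\alpha=3/2$ and, if $m\geq 2$, a negative one for $\alpha=\sqrt2$. Our last result concerns the operators
\[
\La=\sum_{i,j=1}^{m+k}X_i(a_{ij}X_j)
\]
of \cite{GV}, where the $X_i$ are the vector fields \eqref{X}.

\begin{thrm}\label{T3}
If $[a_{ij}]$ satisfies Hypothesis \ref{H}, then Theorem \ref{T1} holds for the equation $\La u=Vu$, with the same $c_*$.
\end{thrm}

Let us describe the proofs. Theorem \ref{T1} follows from an $L^2$ Carleman estimate which contains no power of $\psi$. As in \cite{J,GS,BMal,DL}, we expand in spherical harmonics; spectral gaps are used for Hardy potentials in \cite{Pa,BMal,Ru}. The homogeneous solutions of $\Ba u=0$ have degrees $\ell+(\alpha+1)j$. For $m\ge2$ and irrational $\alpha$, the gaps between these numbers tend to zero. What saves the argument is a bound for the harmonics which improves as the angular momentum $\ell$ grows.

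In Theorem \ref{T2} the solution passes from each harmonic to the next one. Counterexamples of this kind go back to Pli\'s and Meshkov \cite{Me}; see \cite{FK} for real potentials on cylinders. Here the transitions are obtained from crossings of eigenvalues and a fixed point argument.

Theorem \ref{T3} is proved in two steps, in the spirit of Regbaoui \cite{Re}. It needs a second Carleman estimate, whose weight has a convex correction near $M$. Non-radial corrections of the weight were used for other purposes by Koch and Tataru \cite{KT}.

We do not compute the best value of $c_*$ when it is finite, and we do not address the optimal $L^p$ class of potentials.

Section \ref{S2} contains the preliminaries and the statements of the Carleman estimates, which are proved in Section \ref{S3}. Theorems \ref{T1} and \ref{T3} are proved in Section \ref{S4}, and Theorem \ref{T2} in Section \ref{S5}.

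\section{Preliminary results}\label{S2}

We set
\[
N=m+k,\qquad \beta=\alpha+1,\qquad \vt=\alpha/\beta\in(0,1),\qquad Q=m+\beta k>2,
\]
and $\delta_r(z,t)=(rz,r^\beta t)$. The vector fields
\begin{equation}\label{X}
X_i=\partial_{z_i}\quad(i\le m),\qquad X_{m+j}=|z|^\alpha\partial_{t_j}\quad(j\le k)
\end{equation}
satisfy $\Ba=\sum X_i^2$ and $|X\rho|^2=\psi\le1$. We write $S^{1,2}$ for the space of $u\in L^2$ with $Xu\in L^2$. Smooth functions are locally dense in it, as one sees by mollifying first in $t$ and then in $z$.

A \emph{solution} in $B_R$ is a function $u\in L^2_{\rm loc}(B_R)\cap S^{1,2}_{\rm loc}(B_R\setminus\{0\})$ which satisfies the equation weakly in $B_R\setminus\{0\}$. This includes the $S^{2,2}$ solutions of \cite{BG}. In Theorems \ref{T1} and \ref{T3}, $u$ and $V$ may be complex. The operators are real, so it suffices to prove the Carleman estimates for real functions.

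\begin{hyp}\label{H}
The matrix $A=[a_{ij}]$ is real, symmetric, uniformly positive definite and locally Lipschitz off $M$. For some $\Lambda>0$, the matrix $b=A-I$ satisfies
\[
|b_{ij}|\le\begin{cases}\Lambda\rho,& i,j\le m,\\ \Lambda\rho^{-\alpha}|z|^{\alpha+1},&\text{otherwise},\end{cases}
\qquad
|X_lb_{ij}|\le\begin{cases}\Lambda,& i,j,l\le m,\\ \Lambda\psi^{1/2},&\text{otherwise}.\end{cases}
\]
\end{hyp}

This is slightly weaker than the hypothesis of \cite{GV,BG}. Note that $A\circ\delta_r$ satisfies it with $r\Lambda$ in place of $\Lambda$.

\begin{dfn}
Let $n(r)=\|u\|_{L^2(B_r)}$. We say that $u$ vanishes to infinite order at the origin if $n(r)=O(r^j)$ as $r\to0$, for every $j$.
\end{dfn}

Under \eqref{V}, testing the equation with $u$ times the square of a cutoff gives the Caccioppoli inequality
\begin{equation}\label{cacc}
\|Xu\|_{L^2(r/2<\rho<r)}\le Cr^{-1}n(2r).
\end{equation}
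We also use, for $d>0$, the inequality
\begin{equation}\label{hardy}
\int_0^\ve f^2x^{d-1}dx\le C_d\int_\ve^{2\ve}f^2x^{d-1}dx+C_d\,\ve^2\int_0^{2\ve}(f')^2x^{d-1}dx .
\end{equation}
It follows by applying Hardy's inequality $\int f^2x^{d-1}\le(2/d)^2\int (f')^2x^{d+1}$ to a cutoff of $f$.

\subsection{Spherical harmonics}
Define $\theta\in[0,\pi/2]$ by $|z|^\beta=\rho^\beta\sin\theta$ and $\beta|t|=\rho^\beta\cos\theta$. Put $\omega=z/|z|$, $\omega'=t/|t|$ and $S=\{\rho=1\}$. Then $\psi=\sin^{2\vt}\theta$ and $dz\,dt=\rho^{Q-1}d\rho\,d\sigma$, where
\[
\psi\,d\sigma=\beta^{-k}(\sin\theta)^{1+\frac{m-2}\beta}(\cos\theta)^{k-1}\,d\theta\,d\omega\,d\omega'.
\]
Moreover
\[
\Ba=\psi\Big(\partial_\rho^2+\frac{Q-1}\rho\,\partial_\rho+\rho^{-2}\Delta_S\Big),
\]
with an operator $\Delta_S$ acting on $S$.

Let $\mathcal Y$ and $\mathcal Y'$ run over real orthonormal bases of spherical harmonics on $\mathbb S^{m-1}$ and $\mathbb S^{k-1}$, and let $\ell$ and $j$ be their degrees. On $\mathbb S^0$ the only degrees are $0$ and $1$. For $n\ge0$ put
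\begin{equation}\label{e}
e=c\,\mathcal Y(\omega)\mathcal Y'(\omega')\sin^{\ell/\beta}\theta\,\cos^j\theta\,P_n^{(\nu,\mu)}(\cos2\theta),\qquad
\nu=\frac{2\ell+m-2}{2\beta},\quad\mu=j+\frac{k-2}2 .
\end{equation}
Here $P_n^{(\nu,\mu)}$ is the Jacobi polynomial \cite[Ch.~IV]{Sz}, and $c$ is chosen so that $\int_Se^2\psi\,d\sigma=1$. Since $\nu,\mu\ge-1/2$, these functions form an orthonormal basis of $\mathcal H=L^2(S,\psi\,d\sigma)$. We call the closed span of those with given $\mathcal Y,\mathcal Y'$ a \emph{sector}. Different sectors are orthogonal in $L^2(d\sigma)$ as well. Set
\[
\kappa=\ell+\beta(j+2n),\qquad \la=\kappa+\frac{Q-2}2=\beta(2n+\nu+\mu+1).
\]

The function $\rho^\kappa e$ is a polynomial in $z$, $t$ and $|z|^{2\beta}$, so it is $C^2$. It is annihilated by $\Ba$, as shown in \cite{DL} for integer $\alpha$. For any $\alpha$, separation of variables reduces this claim to Jacobi's equation for $f=P_n^{(\nu,\mu)}(\cos2\theta)$:
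\begin{equation}\label{jac}
-(\varpi f')'=E\varpi f,\qquad \varpi=\sin^{2\nu+1}\theta\cos^{2\mu+1}\theta,\qquad E=4n(n+\nu+\mu+1).
\end{equation}
Thus $-\Delta_Se=\kappa(\kappa+Q-2)e$. The next lemma estimates $e$ in the norm without the weight $\psi$.

\begin{lemma}\label{L:e}
There is $C=C(m,k,\alpha)$ such that
\[
\int_Se^2\,d\sigma\le C\Big(\frac{\la}{1+\ell}\Big)^{\vt}.
\]
\end{lemma}

\begin{proof}
Normalize $f$ by $\int_0^{\pi/2}f^2\varpi=1$. We must estimate $\int\sin^{-2\vt}\theta\,f^2\varpi$.

Suppose first that $\nu>0$, so that $\nu\ge c(1+\ell)$. Write $P=P_n^{(\nu,\mu)}$ and integrate the derivative of $(1-x)^\nu(1+x)^{\mu+1}P^2$ over $[-1,1]$. The polynomial $(1+x)P'-nP$ is orthogonal to $P$, so we get $\nu\int\cot^2\theta\,f^2\varpi=2n+\mu+1$. That is,
\begin{equation}\label{HF}
\int\sin^{-2}\theta\,f^2\varpi=\frac{\la}{\beta\nu}.
\end{equation}
H\"older's inequality now gives the claim.

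It remains to treat $\nu\le0$, which means $\ell=0$ and $m\le2$. Note that $2\nu+1-2\vt=m/\beta-1>-1$. If $n=0$, the integral is a quotient of Beta functions,
\[
B(\nu+1-\vt,\mu+1)/B(\nu+1,\mu+1)\le C\la^\vt .
\]
Let $n\ge1$, so that $E\ge4(\nu+\mu+2)\ge4$. We have $\int(f')^2\varpi=E$, and $f'$ is a multiple of $\sin\theta\cos\theta\,P_{n-1}^{(\nu+1,\mu+1)}(\cos2\theta)$. The parameters $(n-1,\nu+1,\mu+1)$ give the same $\la$. Hence \eqref{HF} and H\"older's inequality yield
\begin{equation}\label{der}
\int\sin^{-2\vt}\theta\,(f')^2\varpi\le CE\la^\vt.
\end{equation}
Let $\eta=(\sin^2\theta+1/E)^{-\vt}$, so that $|\eta'|\le\sqrt E\,\eta$. Multiplying \eqref{jac} by $\eta f$ and integrating, we find
\[
\int\eta f^2\varpi\le\frac3E\int\eta(f')^2\varpi\le C\la^\vt .
\]
This bounds the contribution of $\theta\ge\ve:=E^{-1/2}$. On $(0,2\ve)$ we have $\cos^{2\mu+1}\theta\ge c$, so $\varpi\sin^{-2\vt}\theta$ is comparable to $\theta^{m/\beta-1}$. The contribution of $(0,\ve)$ is then bounded by \eqref{hardy} and \eqref{der}.
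\end{proof}

\subsection{The Carleman estimates}
For $\tau\ge2$ let
\[
\|v\|_\tau^2=\int_{\R^N}\rho^{-2\tau-Q}|v|^2\,dz\,dt .
\]
Let $\mathcal K(\tau)\in(0,\infty]$ be the best constant in the inequality
\begin{equation}\label{car1}
\|v\|_\tau\le\mathcal K(\tau)\,\|\rho^2\Ba v\|_\tau ,
\end{equation}
among all $v$ for which both norms are finite. Here $\Ba v$ is taken in the sense of distributions on $\R^N\setminus\{0\}$.

\begin{thrm}\label{C1}
We always have $\liminf_{\tau\to\infty}\mathcal K(\tau)<\infty$. This lower limit is $0$ if $m=1$ or $\alpha$ is not badly approximable.
\end{thrm}

The second estimate is needed only for Theorem \ref{T3}. Fix $L=2^{18}$ and $\Omega=\{1/(8L)<\rho<L\}$.

\begin{thrm}\label{C2}
There are $\Lambda_0,\tau_0,C>0$ and, for each $\tau\ge\tau_0$, a function $\Phi$ with $0\le\Phi-\rho^{-1/8}\le1/4$ in $\Omega$, with the following property. If Hypothesis \ref{H} holds in $B_L$ with $\Lambda\le\Lambda_0$, then
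\[
\|e^{\tau\Phi}v\|_{L^2}\le C\tau^{-1/\beta}\|e^{\tau\Phi}\La v\|_{L^2}
\]
for all $v\in S^{1,2}$ supported in $\{1/(4L)\le\rho\le L/2\}$ with $\La v\in L^2$.
\end{thrm}

\section{Proof of the Carleman estimates}\label{S3}

\begin{proof}[Proof of Theorem \ref{C1}]
Let $F=\rho^2\Ba v$ and $s=\log\rho$. For $e$ as in \eqref{e} put
\[
v_e(s)=\int_Sv\,e\,\psi\,d\sigma,\qquad F_e(s)=\int_SF\,e\,d\sigma .
\]
Testing against the $C^2$ functions $\chi(\rho)e$, with $\chi\in C_0^\infty(0,\infty)$, gives
\[
(\partial_s-\kappa)(\partial_s+\kappa+Q-2)v_e=F_e .
\]
By Plancherel's theorem,
\[
\|e^{-\tau s}v_e\|_{L^2(\R)}\le\frac{\|e^{-\tau s}F_e\|_{L^2(\R)}}{|\kappa-\tau|(\kappa+\tau)} .
\]
The sectors are orthogonal for $\|\cdot\|_\tau$, so we may assume that $v$ and $F$ lie in a single sector. There we use $|F_e|\le\|e\|_{L^2(d\sigma)}\|F\|_{L^2(d\sigma)}$, the triangle inequality in $v=\sum_nv_ee$, and Lemma \ref{L:e}. This gives
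\[
\mathcal K(\tau)\le C\sup_{\ell,j}\sum_{n\ge0}\frac{(1+\ell)^{-\vt}(\kappa+\tau)^{\vt-1}}{|\kappa-\tau|}.
\]
Within a sector the numbers $\kappa$ have spacing $2\beta>2$. The terms with $|\kappa-\tau|\ge1$ therefore contribute $O(\tau^{\vt-1}\log\tau)$. There is at most one other term, and it occurs only if $\ell\le\tau+1$. Hence
\begin{equation}\label{K}
\mathcal K(\tau)\le C\tau^{\vt-1}\log\tau+C\max_{\ell\le\tau+1}\frac{\tau^{\vt-1}}{(1+\ell)^\vt\dist(\tau-\ell,\beta\Z)},
\end{equation}
where $\ell\in\{0,1\}$ if $m=1$.

For $\eta>0$ and large $T$, let $I=[T,T+\beta]$ and
\[
E_\ell=\big\{\tau\in I:\ \dist(\tau-\ell,\beta\Z)<\eta^{-1}T^{\vt-1}(1+\ell)^{-\vt}\big\}.
\]
If $\tau\in I$ avoids $E_\ell$ for all the relevant $\ell\le2T$, then the maximum in \eqref{K} is at most $\eta$. Since $\vt<1$,
\begin{equation}\label{meas}
\sum_{\ell\le\ell_0}|E_\ell|\le C\eta^{-1}(\ell_0/T)^{1-\vt},\qquad\ell_0\ge1 .
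\end{equation}
Taking $\ell_0=2T$ and $\eta$ large, we find such a $\tau$ for every large $T$. This proves the first assertion. If $m=1$, we can take $\ell_0=1$ and $\eta$ arbitrarily small.

Finally, suppose that $\alpha$ is not badly approximable. Then there are integers $q\to\infty$ and $a=a(q)$ with $q|q\beta-a|\to0$. Fix $\eta>0$. By \eqref{meas} there is $\ve>0$ such that $\sum_{\ell\le\ve T}|E_\ell|<\beta/4$ for all large $T$. Let $T=16\eta^{-1}\ve^{-\vt}q$.

A number $\ell+\beta i$ with $0\le\ell\le2T$, $i\in\Z$, which lies within distance $1$ of $I$, has $|i|\le2T$. Its distance from $q^{-1}\Z$ is therefore at most $2T|\beta-a/q|$, which is less than $1/(16q)$ for large $q$. The points $\tau\in I$ with $\dist(\tau,q^{-1}\Z)\ge1/(8q)$ form a set of measure at least $\beta/2$. Each of them satisfies
\[
\dist(\tau-\ell,\beta\Z)\ge\frac1{16q}=\eta^{-1}\ve^{-\vt}T^{-1},\qquad \ell\le2T,
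\]
and so avoids $E_\ell$ for $\ve T<\ell\le2T$. Some of these points also avoid the remaining $E_\ell$. Since $\eta$ is arbitrary, $\liminf\mathcal K=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C2}]
\emph{Step 1: notation and the weight.} Put
\[
y=|z|^\beta/\beta,\qquad Y_i=|z|^{-\alpha}X_i,\qquad d\mathfrak m=|z|^{2\alpha}dz\,dt .
\]
We identify a vector field with its components $\zeta=(\zeta',\zeta'')\in\R^m\times\R^k$ in the frame $Y_i$, and write $\nabla=(Y_1,\dots,Y_N)=(\nabla',\nabla_t)$. In this proof, divergences and integrals refer to $\mathfrak m$ unless $dz\,dt$ is displayed. Then
\[
D:=|z|^{-2\alpha}\La=\dv(A\nabla),\qquad D_0:=|z|^{-2\alpha}\Ba=\dv\nabla .
\]
For $i,j\le m$ we have $Y_iy=\omega_i$ and $\dv Y_i=\vt\omega_i/y$, and $[Y_i,Y_j]$ is a combination of $Y_1,\dots,Y_m$ with coefficients $O(1/y)$. All other brackets and divergences of the frame vanish. The field $y\nabla y=\beta^{-1}z\cdot\nabla_z$ satisfies
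\[
[Y_i,y\nabla y]=Y_i\quad(i\le m),\qquad \dv(y\nabla y)=d:=(m+2\alpha)/\beta .
\]
In $\Omega$, Hypothesis \ref{H} gives
\begin{equation}\label{b}
\begin{gathered}
|b|+|\nabla_tb|\le C\Lambda,\qquad|\nabla'b|\le C\Lambda y^{-\vt},\\
|b_{ij}|\le C\Lambda y\quad\text{and}\quad|\nabla b_{ij}|\le C\Lambda\qquad\text{if }\max(i,j)>m .
\end{gathered}
\end{equation}
If $f$ is a smooth function of $\rho$, then $\nabla'f=O(y)$ and $Y_iY_jf=O(1)$ in $\Omega$. Hence \eqref{b} implies
\begin{equation}\label{cut}
|Df|\le C_f(1+\Lambda)\quad\text{in }\Omega .
\end{equation}

Let $p=1/(4\beta)$. We shall choose, in this order, $\ve_1$ small, $K\geq1$ large, $\ve_2$ small, and finally $\tau_0\ge K$ large and $\Lambda_0$ small. Put
\[
y_0=(K/\tau)^{\frac1{1+p}},\qquad\yy=(y^2+y_0^2)^{1/2},\qquad h=\yy^{p-1},\qquad g=\yy^{3p-1}=\yy^2h^3 .
\]
Since $1-\vt=4p$, in $\Omega$ we have
\begin{equation}\label{rel}
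\begin{gathered}
1\le Cg,\qquad g\le Ch,\qquad h\le\tau,\qquad yh\le C,\qquad y^{1-\vt}h\le Cg,\\
\tau y_0^2h\le K\le\tau\yy^2h,\qquad\text{and so}\qquad K h\yy^{-2}\le\tau h^2\le K^{-1}\tau^2g .
\end{gathered}
\end{equation}
The weight is
\[
\Phi=\Phi_0+\ve_1\Phi_1,\qquad\Phi_0=\rho^{-1/8},\qquad\Phi_1=\yy^{1+p}/(1+p).
\]
Note that $\nabla\Phi_1=hy\nabla y$, and that $0\le\ve_1\Phi_1\le1/4$ if $\ve_1$ is small.

\smallskip
\emph{Step 2: the multiplier inequality.} Let $w\in S^{1,2}$ have compact support in $\Omega$, with $Dw\in L^2(\mathfrak m)$. With $U=\sa A\nabla\Phi,\nabla\Phi\da$, the conjugated operator is
\[
Pw:=e^{\tau\Phi}D(e^{-\tau\Phi}w)=(Dw+\tau^2Uw)-\tau\big(2\sa A\nabla\Phi,\nabla w\da+wD\Phi\big).
\]
For a vector field $\Xi$ define the quadratic form
\[
\mathcal Q^A_\Xi(\zeta)=\sum_i(A\zeta)_i\,\sa[Y_i,\Xi],\zeta\da-\tfrac12\sum_{i,j}(\Xi a_{ij})\zeta_i\zeta_j .
\]
Then Rellich's identity reads
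\begin{equation}\label{rell}
-2\int Dw\;\Xi w=\int2\mathcal Q^A_\Xi(\nabla w)-(\dv\Xi)\sa A\nabla w,\nabla w\da .
\end{equation}

We justify it for the fields used below, which for fixed $\tau$ satisfy $\Xi'=O(y)$ and $Y_i\Xi_l=O(1)$. Pass to the coordinates $(x,t)$, where $x=y\omega$. There $d\mathfrak m=c|x|^{d-m}dx\,dt$, and $\nabla'$ is obtained from $\nabla_x$ by an invertible matrix depending smoothly on $\omega$. The field $\Xi$ is Lipschitz, with $x$-components $O(|x|)$. Let
\[
w_s=w\circ(\mathrm{id}+s\Xi)^{-1},\qquad\mathcal E(w)=\int\sa A\nabla w,\nabla w\da .
\]
A change of variables and dominated convergence show that $\mathcal E(w_s)$ is differentiable at $s=0$, and that its derivative is minus the right-hand side of \eqref{rell}. By convexity, $\mathcal E(w_s)-\mathcal E(w)\ge-2\int Dw\,(w_s-w)$. Also $(w_s-w)/s\to-\Xi w$ in $L^2(\mathfrak m)$. Dividing by $s$ and letting $s\to0^\pm$ proves \eqref{rell}.

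Now multiply $Pw$ by $\mathcal Mw=-(2\Xi w+qw)$, where $q$ is a Lipschitz function. We use \eqref{rell} for the first bracket in $Pw$, and the inequality $a_1a_2\ge-\frac14(a_1-a_2)^2$ for the second. This gives $\int Pw\,\mathcal Mw\ge J_A(w)$, where
\begin{equation}\label{J}
\begin{split}
J_A(w)=\int\Big\{&2\mathcal Q^A_\Xi(\nabla w)+\tau^2(\Xi U)w^2+(q-\dv\Xi)\big(\sa A\nabla w,\nabla w\da-\tau^2Uw^2\big)\\
&+w\sa A\nabla q,\nabla w\da-\frac\tau4\big(2(\Xi-A\nabla\Phi)w+(q-D\Phi)w\big)^2\Big\}.
\end{split}
\end{equation}
We shall choose $\Xi$ and $q$ so that $J_A(w)\ge c\,\mathcal N(w)$, where
\[
\mathcal N(w)=\int h|\nabla'w|^2+\|w\|_*^2,\qquad\|w\|_*^2=\int g\,(|\nabla w|^2+\tau^2w^2).
\]

\smallskip
\emph{Step 3: the case $A=I$.} Let $\mathsf r=(y^2+|t|^2)^{1/2}=\rho^\beta/\beta$ and $\gamma=1/(8\beta)$, so that $\Phi_0=(\beta\mathsf r)^{-\gamma}$. Take
\[
\Xi=\nabla\Phi,\qquad q=q_0:=D_0\Phi+2\Theta+\ve_2g,\qquad\Theta=\gamma(1+\gamma/2)\Phi_0\mathsf r^{-2}.
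\]
For a gradient field, $\mathcal Q^I$ is the Hessian in the metric for which the $Y_i$ are orthonormal. In particular $\Xi U=2\mathcal Q^I_{\nabla\Phi}(\nabla\Phi)$. The Hessians of $y^2/2$ and $\mathsf r^2/2$ are $|\zeta'|^2$ and $|\zeta|^2$. By the chain rule,
\[
\mathcal Q^I_{\nabla\Phi_0}(\zeta)=\gamma\Phi_0\mathsf r^{-2}\big((\gamma+2)\sa\zeta,\nabla\mathsf r\da^2-|\zeta|^2\big),\qquad\mathcal Q^I_{\nabla\Phi_1}(\zeta)\ge p\,h|\zeta'|^2 .
\]
Since $\nabla\Phi_1$ is bounded, we can fix $\ve_1$ so small that
\[
\mathcal Q^I_{\nabla\Phi}(\zeta)+\Theta|\zeta|^2\ge c\,(|\zeta|^2+h|\zeta'|^2),\qquad
\mathcal Q^I_{\nabla\Phi}(\nabla\Phi)-\Theta|\nabla\Phi|^2\ge c\,(1+h|\nabla'\Phi|^2).
\]
Moreover $\nabla'\Phi=(\ve_1h+O(1))\,y\nabla y$, so $1+h|\nabla'\Phi|^2\ge c(1+y^2h^3)$. Hence the first three terms in \eqref{J} add up to at least
\[
c_1\mathcal P+\ve_2\int g|\nabla w|^2-C\ve_2\tau^2\int gw^2,
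\]
where
\[
\mathcal P=\int|\nabla w|^2+h|\nabla'w|^2+\tau^2(1+y^2h^3)w^2 .
\]
So far no constant depends on $K$, $\ve_2$ or $\tau$.

We have $\dv(h^2y\nabla y)\ge h^2(d-2y^2\yy^{-2})$. Multiply this by $\tau w^2$, integrate by parts and use \eqref{rel}:
\[
d\,\tau\int h^2w^2\le2\tau^2\int y^2h^3w^2+2\int\big(h^{1/2}|\nabla'w|\big)\big(\tau yh^{3/2}|w|\big)\le C\mathcal P .
\]
Since $\tau^2g=\tau^2y^2h^3+\tau^2y_0^2h^3\le\tau^2y^2h^3+K\tau h^2$, it follows that
\[
\tau^2\int gw^2\le CK\mathcal P .
\]
Next, $D_0\Phi_1=h\,(d-(1-p)y^2\yy^{-2})$. Thus $|\nabla'q_0|\le Ch/\yy$ and $|\nabla_tq_0|\le C$. By \eqref{rel}, the fourth term in \eqref{J} is at most
\[
C\mathcal P^{1/2}\Big(\int h\yy^{-2}w^2\Big)^{1/2}+C\tau^{-1}\mathcal P\le C(K^{-1/2}+\tau^{-1})\mathcal P
\]
in absolute value. The fifth is at most $C(\tau^{-1}+\ve_2^2)\mathcal P$ in absolute value. Fixing $K$ large, then $\ve_2$ small, then $\tau_0$ large, we obtain $J_I(w)\ge c_2\,\mathcal N(w)$. From now on, constants may depend on $K$ and $\ve_2$.

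\smallskip
\emph{Step 4: general $A$.} Let $\Lambda\le1$ and $\chi=y^2\yy^{-2}$. Take $\Xi=\nabla\Phi+\xi$ and $q=q_0+q_1$, where
\[
\xi=b\nabla\Phi_0+\ve_1\chi\,b\nabla\Phi_1,\qquad q_1=\ve_1\sum_{i,j\le m}b_{ij}\dv\big(\chi\,(Y_j\Phi_1)\,Y_i\big).
\]
The factor $\chi$ serves to make $q_1$ Lipschitz at $M$. By \eqref{b} and \eqref{rel},
\begin{equation}\label{xi}
|\xi'|\le C\Lambda yh,\qquad|\xi''|\le C\Lambda,\qquad
|Y_i\xi_l|\le\begin{cases}C\Lambda h,&i,l\le m,\\ C\Lambda,&\text{otherwise}.\end{cases}
\end{equation}
The field $b\nabla\Phi$ satisfies the same bounds, and $\nabla\Phi$ satisfies them with $1$ in place of $\Lambda$. We also have $|(b\zeta)'|\le C\Lambda(|\zeta'|+y|\zeta|)$. We now compare the terms of \eqref{J} with those for $A=I$, one at a time.

(i) By \eqref{xi}, $\sa[Y_i,\xi],\zeta\da$ is $O(\Lambda)(h|\zeta'|+|\zeta|)$ for $i\le m$, and $O(\Lambda)|\zeta|$ for $i>m$. The same holds for $\nabla\Phi$ without the factor $\Lambda$. Also $|\Xi a_{ij}|\le C\Lambda(1+y^{1-\vt}h)\le C\Lambda g$. Hence
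\[
|\mathcal Q^A_\Xi(\zeta)-\mathcal Q^I_{\nabla\Phi}(\zeta)|\le C\Lambda(h|\zeta'|^2+g|\zeta|^2).
\]

(ii) The function $U_0=|\nabla\Phi|^2$ satisfies $|\nabla'U_0|\le C(1+yh^2)$ and $|\nabla_tU_0|\le C$. The difference $U-U_0$ satisfies the same bounds with a factor $\Lambda$. Hence
\[
|\Xi U-\sa\nabla\Phi,\nabla U_0\da|\le C\Lambda(1+y^2h^3)\le C\Lambda g .
\]

(iii) The difference $\dv\xi-q_1$ consists of terms which are $O(\Lambda)$, and of the terms $\ve_1\chi(Y_ib_{ij})Y_j\Phi_1=O(\Lambda y^{1-\vt}h)$. Hence
\[
q-\dv\Xi=2\Theta+\ve_2g+O(\Lambda g).
\]

(iv) Each divergence in $q_1$ is independent of $t$, is $O(\chi h)$, and has gradient $O(\chi h/y)$. Thus $|q_1|+|\nabla_tq_1|\le C\Lambda h$ and $|\nabla'q_1|\le C\Lambda h/\yy$. Hence
\[
|\sa A\nabla q,\nabla w\da-\sa\nabla q_0,\nabla w\da|\le C\Lambda\big(h\yy^{-1}|\nabla'w|+h|\nabla w|\big).
\]

(v) We have $q-D\Phi=2\Theta+\ve_2g+O(\Lambda h)$ and $\Xi-A\nabla\Phi=-\ve_1(1-\chi)b\nabla\Phi_1$. Since $(1-\chi)y\le y_0$ and $\tau y_0^2h\le K$,
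\[
\tau|(\Xi-A\nabla\Phi)w|^2\le C\Lambda^2h\big(|\nabla'w|^2+y^2|\nabla w|^2\big).
\]

By \eqref{rel} we have $h\yy^{-2}+\tau h^2\le2\tau^2g$. Therefore (i)--(v) give $|J_A(w)-J_I(w)|\le C\Lambda\,\mathcal N(w)$. For $\Lambda_0$ small we conclude that $\int Pw\,\mathcal Mw\ge c\|w\|_*^2$. Since $|\mathcal Mw|\le C(|\nabla w|+\tau|w|)$, this yields
\begin{equation}\label{core}
\|w\|_*^2\le C\int g^{-1}(Pw)^2 .
\end{equation}

\smallskip
\emph{Step 5: passing to Lebesgue measure.} We claim that, for $\phi\in S_0^{1,2}(\Omega)$,
\begin{equation}\label{emb}
\int\phi^2\,dz\,dt\le C\tau^{-1-1/\beta}\|\phi\|_*^2 .
\end{equation}
Indeed, $(1-3p)/(1+p)\ge1-4p=\vt$, so $g^{-1}\le C(y^\vt+\tau^{-\vt})$. Where $y\ge1/\tau$, we get
\[
dz\,dt=cy^{-2\vt}d\mathfrak m\le C\tau^\vt g\,d\mathfrak m ,
\]
and $\vt-2=-1-1/\beta$. On the set $y<1/\tau$ we apply \eqref{hardy} in the variable $|z|$, with $d=m$. The gradient term is at most $C\tau^{-2/\beta}\tau^{-\vt}\|\phi\|_*^2$, and $2/\beta+\vt=1+1/\beta$. This proves \eqref{emb}.

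Let $v$ be as in the theorem, and put $w=e^{\tau\Phi}v$ and $f=e^{\tau\Phi}\La v$. Then $Pw=|z|^{-2\alpha}f$. The right-hand side need not belong to $L^2(\mathfrak m)$, so we first remove it by solving a coercive problem. For a large constant $C_1$, let $w_1\in S_0^{1,2}(\Omega)$ solve
\[
Dw_1-C_1\tau^2w_1=|z|^{-2\alpha}f .
\]
Test with $g^{-1}w_1$, and use $|\nabla g|\le\tau g$ and \eqref{emb}. This gives
\[
I:=\Big(\int g^{-1}(|\nabla w_1|^2+\tau^2w_1^2)\Big)^{1/2}\le C\tau^{-(1+1/\beta)/2}\|f\|_{L^2(dz\,dt)} .
\]
Let $\eta(\rho)$ be a fixed cutoff supported in $\Omega$ and equal to $1$ for $1/(4L)\le\rho\le L/2$. Put $w_2=w-\eta w_1$. By \eqref{cut} and the bound $|D\Phi|\le Ch\le C\tau$,
\[
|Pw_2|\le C\tau(|\nabla w_1|+\tau|w_1|).
\]
In particular $Dw_2\in L^2(\mathfrak m)$, and \eqref{core} gives $\|w_2\|_*\le C\tau I$. Since $g\le C\tau$, also $\|\eta w_1\|_*\le C\tau I$. Applying \eqref{emb} to $w$, we conclude that $\|w\|_{L^2(dz\,dt)}\le C\tau^{-1/\beta}\|f\|_{L^2(dz\,dt)}$.
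\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T3}}\label{S4}

Define $c_*=1/\liminf_{\tau\to\infty}\mathcal K(\tau)$. By Theorem \ref{C1}, it has the properties stated in Theorem \ref{T1}. By \eqref{small} there are $C_1,c,r_0>0$ and a sequence $\tau\to\infty$ such that
\begin{equation}\label{seq}
\rho^2|V|\le C_1\ \text{ in }B_{2r_0},\qquad C_1\mathcal K(\tau)\le1-c .
\end{equation}

In both theorems it suffices to show that $u$ vanishes in some ball $B_r$. Indeed, each component of $B_R\setminus M$ meets $B_r$. In such a component the operator is elliptic with locally Lipschitz coefficients and $V$ is locally bounded, so \cite{AKS} applies.

For $r\le r_0$ let $v=\chi(\rho/r)u$, where $\chi$ is smooth, equal to $1$ on $[0,1/2]$ and supported in $[0,1)$. Since $u$ vanishes to infinite order, \eqref{cacc} shows that $\|v\|_\tau$ and $\|\rho Xv\|_\tau$ are finite for all $\tau$.

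\begin{proof}[Proof of Theorem \ref{T1}]
The equation and \eqref{cacc} give
\begin{equation}\label{err}
\|\rho^2\Ba v\|_\tau\le C_1\|v\|_\tau+C(r/2)^{-\tau-Q/2}\,n(2r).
\end{equation}
We insert this in \eqref{car1} and absorb the first term by \eqref{seq}. Since $\|v\|_\tau\ge(r/4)^{-\tau-Q/2}n(r/4)$, we obtain
\begin{equation}\label{up}
n(r/4)\le C\,2^{-\tau}n(2r),
\end{equation}
with $C$ independent of $r$ and $\tau$. Letting $\tau\to\infty$ along the sequence gives $n(r/4)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose that $n(r)>0$ for all $r$. We derive an upper and a lower bound for $n(r)$ which contradict each other.

\emph{The upper bound.} We show that \eqref{up} still holds for large $\tau$ in the sequence \eqref{seq}, provided that $r=\tau^{-3}$. Write $\Ba v=\La v+\sum X_iG_i$, with $G=-bXv$. Pairing $\La v$ with $\rho^{2-2\tau-Q}\bar v$ gives
\begin{equation}\label{G}
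\|\rho G\|_\tau\le Cr\|\rho Xv\|_\tau\le Cr\big(\tau\|v\|_\tau+\|\rho^2\La v\|_\tau\big).
\end{equation}
For a large constant $C_2$, the form
\[
(v_1,\phi)\mapsto\int\sa Xv_1,X(\rho^{2-2\tau-Q}\bar\phi)\da+C_2\tau^2\rho^{-2\tau-Q}v_1\bar\phi
\]
is bounded and coercive for the norm $\tau\|\phi\|_\tau+\|\rho X\phi\|_\tau$, uniformly in $\tau$. By the Lax--Milgram lemma there is $v_1$ with
\[
\Ba v_1-C_2\tau^2\rho^{-2}v_1=\sum X_iG_i\ \text{ in }\R^N\setminus\{0\},\qquad\tau\|v_1\|_\tau\le C\|\rho G\|_\tau .
\]
Since $\Ba(v-v_1)=\La v-C_2\tau^2\rho^{-2}v_1$, we can apply \eqref{car1} to $v-v_1$. This gives
\[
\|v\|_\tau\le\mathcal K(\tau)\|\rho^2\La v\|_\tau+C\tau\|\rho G\|_\tau .
\]
For $r=\tau^{-3}$, \eqref{G} turns this into $\|v\|_\tau\le(\mathcal K(\tau)+C/\tau)\|\rho^2\La v\|_\tau$. By \eqref{cut} and scaling, \eqref{err} holds for $\La$. As before we obtain \eqref{up}, and hence
\begin{equation}\label{up2}
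n(\tau^{-3}/4)\le C\,2^{-\tau}
\end{equation}
along the sequence.

\emph{The lower bound.} For $r\le r_1$, with $r_1$ small, Theorem \ref{C2} applies to the matrix $A\circ\delta_r$. We use it for $u\circ\delta_r$ times a radial cutoff which equals $1$ for $1/(2L)\le\rho\le L/4$ and is supported in $1/(4L)\le\rho\le L/2$. The rescaled potential is bounded in $\Omega$ uniformly in $r$, so it is absorbed for all $\tau\ge\tau_1$, with $\tau_1$ independent of $r$.

The weight satisfies $\Phi\ge1$ for $\rho\le1$, $\Phi\le6$ for $\rho\ge1/(4L)$, and $\Phi\le1/2$ for $\rho\ge L/4$. Together with \eqref{cacc} and \eqref{cut}, this gives
\[
n(r)\le C\big(e^{5\tau}n(r/L)+e^{-\tau/2}n(Lr)\big),\qquad\tau\ge\tau_1,\quad r\le r_1 .
\]
Let $d_j=\log\big(n(r_1L^{-j})/n(r_1L^{-j-1})\big)\ge0$. Taking $r=r_1L^{-j-1}$ and $\tau=\tau_1+2d_j+2\log(2C)$, we find $d_{j+1}\le10d_j+C'$. Since $10<L^{1/4}$, summing over $j$ gives
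\[
n(r)\ge\exp(-Cr^{-1/4})
\]
for small $r$. In particular $n(\tau^{-3}/4)\ge\exp(-C\tau^{3/4})$, which contradicts \eqref{up2} for large $\tau$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S5}

All functions in this section are real, and $\|\cdot\|$ is the norm of $\mathcal H$. Let $H$ be the self-adjoint operator on $\mathcal H$ defined by $He=\la^2e$, that is, $H=-\Delta_S+(Q-2)^2/4$. It has compact resolvent. Put $\|f\|_1=\|(1+H)^{1/2}f\|$.

If $s=-\log\rho$ and $u=\rho^{-(Q-2)/2}v(s,\cdot)$, then $\Ba u=\psi\rho^{-2}Wu$ is equivalent to
\begin{equation}\label{cyl}
v_{ss}-Hv=Wv .
\end{equation}
We look for a bounded $W$ and a solution $v$ which decays faster than every exponential as $s\to+\infty$. The first lemma shows that an eigenvalue can be driven continuously to infinity by uniformly bounded potentials. The second shows that a solution of \eqref{cyl} can follow it.

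\begin{lemma}\label{L:path}
Let $m\ge2$ and let $\alpha$ be badly approximable. There are $C_*>0$ and a smooth path $p\mapsto(W_p,\la_p,\phi_p)\in C(S)\times(0,\infty)\times\mathcal H$, $p\ge0$, such that
\[
0\le W_p\le C_*,\qquad(H+W_p)\phi_p=\la_p^2\phi_p,\qquad\|\phi_p\|=1,\qquad\phi_p\ne0\ \text{a.e.},
\]
and $\la_p\to\infty$ as $p\to\infty$.
\end{lemma}

\begin{proof}
Fix one harmonic $\mathcal Y$ of each degree $\ell\ge0$, and take $j=0$. On the corresponding sector $\mathcal H_\ell$, the operator $H$ has simple eigenvalues $\la^2$, with $\la=\ell+2\beta n+(Q-2)/2$. Since $\beta$ is irrational, the numbers $\la$ are distinct for distinct $(\ell,n)$. List them as $\la^{(1)}<\la^{(2)}<\cdots$, with indices $(\ell_i,n_i)$ and eigenfunctions $e_i$. We claim that, for large $i$,
\begin{equation}\label{gaps}
\la^{(i+1)}-\la^{(i)}\le C/\la^{(i)},\qquad|\ell_{i+1}-\ell_i|\ge c\,\la^{(i)} .
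\end{equation}

The number $2\beta$ is badly approximable. Given an integer $T\ge2$, Dirichlet's theorem provides coprime $a,q$ with $1\le q\le T$ and $|2\beta q-a|<1/T$. Necessarily $q\ge cT$. For $0\le n<q$ the point $2\beta n$ is within $1/T$ of $na/q$. Hence these points are $C/T$-dense modulo $1$. Taking $T$ close to $\la^{(i)}/(4\beta)$ gives the first inequality in \eqref{gaps}. That inequality forces $n_{i+1}\ne n_i$, and then
\[
\frac{c}{|n_{i+1}-n_i|}\le\dist\big(2\beta(n_{i+1}-n_i),\Z\big)\le\frac C{\la^{(i)}} .
\]
Since $|\ell_{i+1}-\ell_i|\ge2\beta|n_{i+1}-n_i|-1$, the second inequality follows.

The diagonal coefficient in the three-term recurrence for Jacobi polynomials \cite[(4.5.1)]{Sz} gives
\[
\sa\sin^2\theta\,e,e\da_{\mathcal H}=\frac12+\frac{\nu^2-\mu^2}{2((\la/\beta)^2-1)}=\frac12+\frac{\ell^2}{2\la^2}+O(\la^{-1}).
\]
By \eqref{gaps}, for each large $i$ one of the two functions $G=\sin^2\theta$, $G=\cos^2\theta$ satisfies
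\[
\sa Ge_i,e_i\da_{\mathcal H}-\sa Ge_{i+1},e_{i+1}\da_{\mathcal H}\ge c .
\]

Multiplication by $G$ preserves each $\mathcal H_\ell$. Inside $\mathcal H_{\ell_i}$, the eigenvalue $(\la^{(i)})^2$ is at distance at least $c\la^{(i)}$ from the rest of the spectrum. Fix $C_*$ and let $i$ be large. For $0\le a\le C_*$, the restriction of $H+aG$ to $\mathcal H_{\ell_i}$ then has a simple eigenvalue
\[
E_i(a)=(\la^{(i)})^2+a\sa Ge_i,e_i\da_{\mathcal H}+O(C_*^2/\la^{(i)}),
\]
with a normalized eigenfunction $e_i(a)$. Both are analytic in $a$, and $e_i(0)=e_i$. Define $E_{i+1}(a)$ and $e_{i+1}(a)$ in the same way, with the same $G$. By \eqref{gaps},
\[
0<E_{i+1}(0)-E_i(0)\le C,\qquad E_{i+1}(C_*)-E_i(C_*)\le C-cC_*+o(1).
\]
If $C_*$ is large enough, independently of $i$, the two branches therefore meet at some $a_i\in(0,C_*)$.

We join $e_i$ to $e_{i+1}$ in three stages. First follow $e_i(a)$ from $a=0$ to $a=a_i$. Next rotate $e_i(a_i)$ into $e_{i+1}(a_i)$; these are orthonormal eigenfunctions of $H+a_iG$ with the same eigenvalue. Finally follow $e_{i+1}(a)$ back to $a=0$. Along the way the eigenvalue is at least $(\la^{(i)})^2$.

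Concatenate these paths for all large $i$, and parametrize them so that they are constant near the junctions. Each $\phi_p$ is independent of $\omega'$ and real analytic on the connected set $(0,\pi/2)\times\mathbb S^{m-1}$. Hence $\phi_p\ne0$ almost everywhere.
\end{proof}

\begin{lemma}\label{L:follow}
For such a path there are a smooth function $p:\R\to[0,\infty)$ with $p(s)\to\infty$ as $s\to\infty$, and a continuous $W$ on $\R\times S$ with $|W|\le C_*+1$, such that \eqref{cyl} has a weak solution
\[
v(s)=\exp\Big(-\int_0^s\la\Big)\big(\phi(s)+r(s)\big),\qquad\|r(s)\|_1+\|r'(s)\|\le\tfrac12 .
\]
Here $\la(s)=\la_{p(s)}$ and $\phi(s)=\phi_{p(s)}$, and they satisfy $|\la'|+\|\phi'\|\le1$.
\end{lemma}

\begin{proof}
Write $W=W_{p(s)}+w(s)$, and put
\[
\mathcal L_p(r,w)=r''-2\la_pr'-(H+W_p-\la_p^2)r-w\phi_p .
\]
Then \eqref{cyl} becomes
\begin{equation}\label{nl}
\mathcal L_{p(s)}(r,w)-\la'r=wr+F,\qquad F=-\phi''+2\la\phi'+\la'\phi .
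\end{equation}
We treat both $r$ and $w$ as unknowns, and measure them by
\[
|(r,w)|(s)=\|r(s)\|_1+\|r'(s)\|+\|w(s)\|_{C(S)} .
\]

\emph{Frozen coefficients.} Fix $q\ge0$. We claim that $\mathcal L_q$ has a linear right inverse $R_q$ on $C_b(\R;\mathcal H)$, with $\sup|R_qf|\le K_q\sup\|f\|$ for some $K_q\ge1$.

Let $\Pi$ be the orthogonal projection onto the finite dimensional kernel of $H+W_q-\la_q^2$. The map $w\mapsto\Pi(w\phi_q)$ takes $C(S)$ onto this kernel. Indeed, an element $\tilde\phi$ of the kernel orthogonal to its range satisfies $\tilde\phi\,\phi_q=0$, and so $\tilde\phi=0$. Using a linear right inverse of this map, choose $w(s)$ with $\Pi(f(s)+w(s)\phi_q)=0$.

On the eigenspace of $H+W_q$ with eigenvalue $a^2\ne\la_q^2$, $a>0$, define $r$ by convolving $f+w\phi_q$ with the Green function
\[
g_a(s)=-\frac{e^{\la_qs-a|s|}}{2a}\quad(a>\la_q),\qquad g_a(s)=\frac{e^{\la_qs}\sinh(a|s|)}a\,\mathbf 1_{s<0}\quad(a<\la_q).
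\]
The spectrum is discrete, so $(1+a)|g_a|+|g_a'|\le C_qe^{-c_q|s|}$ uniformly in $a$. This proves the claim. The functions $r$, $r'$ and $w$ are continuous in the respective norms.

\emph{Patching.} The operator $\mathcal L_p-\mathcal L_q$ contains neither $r''$ nor $H$. Hence each $q$ has a bounded neighborhood $J_q$ such that
\[
\|(\mathcal L_p-\mathcal L_q)(r,w)\|\le\frac{|(r,w)|}{100K_q},\qquad p\in J_q .
\]
Extract a locally finite subcover of $[0,\infty)$. Choose a continuous function $\epsilon(p)>0$ with $\epsilon\le10^{-3}K_q^{-2}$ on each $J_q$ of the subcover. Then choose a locally finite family of smooth functions $\chi_i(p)$ with the following properties: $\sum\chi_i^2=1$; at most two of them are nonzero at any point; the support of $\chi_i$ lies in a member $J_{q_i}$ of the subcover; and $\epsilon$ varies on that support by a factor at most $2$.

Let $p(s)$ be smooth and nondecreasing, vanishing for $s\le0$ and tending to infinity. By letting it cross each interval $[j,j+1]$ slowly enough, we can make $|p'|+|p''|$ smaller than any prescribed positive continuous function of $p(s)$. Regard $\chi_i$ and $\epsilon$ as functions of $s$. For continuous $f:\R\to\mathcal H$ put
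\[
\|f\|_\epsilon=\sup_s\frac{\|f(s)\|}{\epsilon(s)},\qquad(r_f,w_f)=\sum_i\chi_iR_{q_i}(\chi_if).
\]
On the support of $\chi_i$ we have $|R_{q_i}(\chi_if)|\le2K_{q_i}\epsilon\|f\|_\epsilon$. Therefore
\begin{equation}\label{rw}
|(r_f,w_f)|^2\le0.016\,\epsilon\,\|f\|_\epsilon^2 .
\end{equation}

Write $\mathcal L_{p(s)}(r_f,w_f)-\la'r_f=f+\mathcal Rf$. The differences $\mathcal L_{p(s)}-\mathcal L_{q_i}$ contribute at most $0.04\|f\|_\epsilon$ to $\|\mathcal Rf\|_\epsilon$. Every other term in $\mathcal Rf$, and every term in $F$, contains a factor $p'$ or $p''$, multiplied by a quantity which is locally bounded in $p$. If $p(s)$ is slow enough, we thus have
\[
\|\mathcal Rf\|_\epsilon\le0.1\|f\|_\epsilon,\qquad\|F\|_\epsilon\le\tfrac12,\qquad|\la'|+\|\phi'\|\le1 .
\]
By \eqref{rw}, the map $f\mapsto F-\mathcal Rf+w_fr_f$ is a contraction of the unit ball of $\|\cdot\|_\epsilon$ into itself. Its fixed point gives a solution of \eqref{nl}, and $|(r,w)|\le1/2$ by \eqref{rw}.
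\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
With $v$ and $W$ from Lemma \ref{L:follow}, put
\[
u=\rho^{-(Q-2)/2}v,\qquad V=\psi\rho^{-2}W .
\]
Then $|V|\le(C_*+1)\psi\rho^{-2}$, and $\|v(s)\|>0$ for every $s$. Since $\|\phi_p\|_1\le1+\la_p$, $|\la'|\le1$ and $\la(s)\to\infty$, we have
\[
\|v(s)\|_1+\|v'(s)\|=O(e^{-js})\quad\text{as }s\to\infty,\ \text{ for every }j .
\]

By Lemma \ref{L:e} and the Cauchy--Schwarz inequality in each sector, $\|f\|_{L^2(d\sigma)}\le C\|f\|_1$; here we use that $\sum_n\la^{\vt-2}$ is bounded uniformly over the sectors. For finite sums of harmonics, the polar form of $\Ba$ gives
\[
\int_S|Xu|^2d\sigma\le C\rho^{-Q}\big(\|v'\|^2+\|v\|_1^2\big).
\]
Applying the spectral projections of $H$ to \eqref{cyl} and passing to the limit, we see that $u\in S^{1,2}_{\rm loc}(\R^N\setminus\{0\})$ and that $\Ba u=Vu$ weakly. The same bounds show that $u$, $Xu$ and $Vu$ vanish to infinite order at the origin. In particular, the equation also holds across the origin.
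\end{proof}

This solution also lies in the class $S^{2,2}$ used in \cite{BG}. Indeed, $u$, $Xu$ and $\Ba u$ are locally in $L^2$. After a cutoff, a Fourier transform in $t$ and a dilation, the inclusion $X_iX_ju\in L^2_{\rm loc}$ reduces to the standard estimate for the anharmonic oscillator in $L^2(\R^m)$,
\[
\|\nabla^2f\|+\||z|^\alpha\nabla f\|+\||z|^{2\alpha}f\|+\||z|^{\alpha-1}f\|\le C\|(-\Delta+|z|^{2\alpha})f\| .
\]
When $\alpha<1$, the last term on the left is controlled by Hardy's inequality, since $m\ge2$.

\end{document}
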